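\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\C}{\mathbf C}
\newcommand{\R}{\mathbf R}
\newcommand{\B}{\mathbf B}
\newcommand{\A}{\mathcal A}
\newcommand{\D}{\mathcal D}
\newcommand{\HH}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{bigtheorem}{Theorem}
\renewcommand{\thebigtheorem}{\Alph{bigtheorem}}
\numberwithin{equation}{section}

\begin{document}
\title[CR manifolds of finite type]{CR manifolds of finite type with nonproper automorphism groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the smooth CR 3-manifolds of finite type whose automorphism groups do not act properly. In higher dimensions we do the same for pseudoconvex CR manifolds of finite type and Levi corank at most one. The compact examples are the ellipsoids $|z_1|^{2m}+|z'|^2+|w|^2=1$, and the noncompact ones are homogeneous polynomial models. This extends the theorems of Lee and Schoen beyond the strictly pseudoconvex case. The manifolds need not be real analytic or locally embeddable, and in dimension 3 they need not be pseudoconvex.
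\end{abstract}
\maketitle

\section{Introduction}

This paper extends the compactness theorem for CR automorphism groups to manifolds whose Levi form may degenerate. Call a smooth CR manifold $M$ of hypersurface type and dimension $2n+1\ge3$ \emph{admissible} if it is of finite type and its Levi form at each point is semidefinite, of either sign, with kernel of dimension at most one. When $n=1$ the condition on the Levi form is vacuous, and admissible just means that the Levi distribution is bracket generating.

Write $z=(z_1,z')\in\C\times\C^{n-1}$. The basic examples are
\begin{align*}
\Sigma_m&=\{|z_1|^{2m}+|z'|^2+|w|^2=1\},\qquad m=1,2,\dots,\\
M_P&=\{\Im w=P(z_1)+|z'|^2\}.
\end{align*}
Here $P\neq0$ is a real polynomial in $z_1,\bar z_1$ without harmonic terms, subharmonic if $n\ge2$. We call $M_P$ a \emph{model}.

\begin{bigtheorem}\label{A}
Let $M$ be a connected admissible CR manifold. Its group $\A(M)$ of CR automorphisms acts properly unless $M$ is globally CR equivalent to some $\Sigma_m$, or to a model $M_P$ with $P$ homogeneous. In particular, if $M$ is compact, then $\A(M)$ is compact unless $M$ is CR equivalent to some $\Sigma_m$.
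\end{bigtheorem}

Properness is meant in the strong sense: if $f_j\in\A(M)$ and the sequences $x_j$ and $f_j(x_j)$ converge in $M$, then a subsequence of $f_j$ converges to an automorphism, with all derivatives on compact sets. All the listed exceptions occur. A homogeneous model has dilations fixing the origin, and the Cayley transform carries those of $M_{|z_1|^{2m}}$ to $\Sigma_m$.

The strictly pseudoconvex case of Theorem \ref{A} is known.

\begin{theorem}
Let $M$ be connected and strictly pseudoconvex.
\begin{enumerate}
\item \textup{(J. M. Lee \cite{Lee})} If $M$ is compact and is not the sphere, the identity component of $\A(M)$ is compact.
\item \textup{(R. Schoen \cite{Schoen})} If $M$ is neither the sphere nor the Heisenberg group, $\A(M)$ acts properly.
\end{enumerate}
\end{theorem}

The second statement was conjectured in \cite{Lee}, and C. Frances \cite{Frances} extended it to parabolic geometries of rank one. The proofs use the CR Yamabe operator or the Cartan connection, and neither is available at a Levi degenerate point. The closest global results in the degenerate case concern domains.

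\begin{theorem}
\textup{(E. Bedford and S. Pinchuk \cite{BP1,BP2})}
Let $\Omega\subset\C^{n+1}$ be a smoothly bounded domain with noncompact automorphism group. Suppose that $\partial\Omega$ is pseudoconvex, of finite type and of Levi corank at most one, or that $n=1$ and $\partial\Omega$ is real analytic. Then $\Omega$ is biholomorphic to the domain bounded by some $\Sigma_m$.
\end{theorem}

The proof takes place inside $\Omega$, using normal families of holomorphic maps. An abstract CR manifold has no inside, and may have no nonconstant CR functions even locally. For abstract germs, K.-T. Kim and J.-C. Yoccoz \cite{KY} proved that a contracting automorphism forces a weighted homogeneous polynomial equation. A nonproper action does not obviously supply a contraction, and much of our work goes into producing one.

Finite type cannot be omitted from Theorem \ref{A}. If $\phi$ is a nonconstant real analytic function on a compact Riemann surface $S$, the closure of $\{\Im w=\phi(z)\}$ in $S\times\mathbf P^1$ is a compact CR 3-manifold, Levi nondegenerate on a dense set, on which the translations of $w$ act nonproperly. Semidefiniteness cannot be omitted either, because of the indefinite quadrics and the examples of \cite{CCM}. The restriction on the corank, on the other hand, comes from our scaling method. The expected general statement is the following, which we do not prove for corank greater than one.

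\begin{conjecture}
A connected pseudoconvex CR manifold of finite D'Angelo type with nonproper automorphism group is equivalent to $\{\Im w=\Phi(z)\}$ or $\{|w|^2+\Phi(z)=1\}$, with $\Phi$ a weighted homogeneous polynomial.
\end{conjecture}

We divide Theorem \ref{A} into two parts. A sequence in $\A(M)$ is \emph{collapsing} if, for some $q\in M$, it converges to a constant uniformly on compact subsets of $M\setminus\{q\}$.

\begin{bigtheorem}\label{B}
Let $M$ be connected and admissible, and suppose $\A(M)$ does not act properly. Then either $M$ is equivalent to a homogeneous model, or $M$ is compact and has a collapsing sequence.
\end{bigtheorem}

\begin{bigtheorem}\label{C}
A compact, connected, admissible CR manifold with a collapsing sequence is equivalent to some $\Sigma_m$.
\end{bigtheorem}

Theorem \ref{A} follows at once. The idea of Theorem \ref{B} is that at small scales $M$ looks like a model, and an automorphism looks like a local equivalence between models. We show that such an equivalence either multiplies the standard contact form by a constant or covers a M\"obius map with a pole. If poles never appear, automorphisms have uniformly bounded distortion. If a pole appears, some automorphism turns a small sphere inside out, and $M$ is compact. For Theorem \ref{C} we follow the plan of Bedford and Pinchuk, which is to construct a parabolic vector field and study it at $q$. In both proofs a hypoelliptic estimate replaces holomorphic extension.

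Section \ref{background} sets up the scaling, Section \ref{models} treats maps between models, and Section \ref{regularity} proves the estimate. Theorems \ref{B} and \ref{C} are proved in Sections \ref{distortion} and \ref{compactification}.

\section{Background}\label{background}

Let $\HH\subset TM\otimes\C$ be the CR bundle and $H=\Re(\HH\oplus\overline\HH)$. We say that $M$ has \emph{finite type} at $x$ if, for some $k$, no smooth immersion $\gamma\colon(\C,0)\to(M,x)$ satisfies $\partial\gamma/\partial\bar\zeta\in\overline\HH$ up to an error $O(|\zeta|^k)$. For hypersurfaces in $\C^{n+1}$ this follows from finite D'Angelo type.

From now on $M$ is admissible and carries an auxiliary Riemannian metric. All CR embeddings are between manifolds of equal dimension. Unless stated otherwise, maps and structures converge with all derivatives on compact sets, and we pass to subsequences without changing notation. The notation $O(\delta^\infty)$ means $O(\delta^N)$ for every $N$.

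On a model put $\Phi=P(z_1)+|z'|^2$. We use the coordinates $(z,t=\Re w)\in\C^n\times\R$, with open unit ball $\B$, and set
\[
\theta=dw-2i\,\partial\Phi=dt+i(\bar\partial\Phi-\partial\Phi),\qquad T=\partial_t .
\]
A \emph{CR vector field} is a real vector field whose flow preserves $\HH$. On the dense Levi nondegenerate set $\{P_{z_1\bar z_1}\ne0\}$ we use the following classical facts; see \cite{BER,CM}. Germs of CR vector fields form a finite-dimensional Lie algebra. CR vector fields and local CR equivalences extend holomorphically, and we identify a holomorphic field $Y$ with $Y+\overline Y$. A CR vector field $v$ is determined by $\theta(v)$. If two CR vector fields transverse to $H$ are pointwise proportional, their ratio is locally constant.

The scaling below is an abstract version of the one used for domains in \cite{BP1,Catlin}. By formal integrability, at each $x\in M$ there are smooth functions $(z,w)$ that vanish at $x$ and are CR to infinite order there, such that $(z,t=\Re w)$ are coordinates and $dw(x)$ is a real unit conormal to $H$. We call them a \emph{normal chart} if
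\begin{multline}\label{normal}
\Im w=P_x(z_1)+|z'|^2+2\Re\langle Q_x(z_1),z'\rangle\\
+O\big(|z_1|^{d+1}+|z'|^2|z|+|t||z|+t^2\big),
\end{multline}
where $P_x$ and the vector $Q_x$ contain only monomials $z_1^j\bar z_1^k$ with $j,k\ge1$ and $j+k\le d$. To obtain this form, first diagonalize the Levi form. Then, degree by degree, remove pluriharmonic terms by adding a polynomial in $z$ to $w$, and remove the terms $z_1^k\bar z_\alpha$, $\alpha\ge2$, by adding multiples of $z_1^k$ to $z_\alpha$.

For $x$ in a neighborhood of a compact set $K$, this construction and Borel's lemma give charts that are defined on balls of fixed radius and are bounded in $C^\infty$ together with their inverses. We always use such a bounded family. It need not be continuous in $x$.

Let $\|\cdot\|$ denote the largest modulus of a coefficient of a polynomial. If $x_j\to x$ and the coefficients of $P_{x_j}$ of degree at most $k$ tend to zero, then in a limit chart the curve $z'=t=0$ is holomorphic up to $O(|\zeta|^k)$. By finite type and compactness, we may therefore fix $d$ so large that $\|P_x\|\ge c>0$ near $K$.

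For $0<\delta\le\delta_0$, with $\delta_0$ small, define $r=r(x,\delta)$ by
\[
\max\big(\|\delta^{-1}P_x(r\,\cdot)\|,\ \|\delta^{-1/2}Q_x(r\,\cdot)\|\big)=1 .
\]
Then
\begin{equation}\label{r}
\delta^{1/2}\lesssim r\lesssim\delta^{1/d},\qquad
A^{1/2d}\le\frac{r(x,A\delta)}{r(x,\delta)}\le A^{1/2}\quad(A\ge1).
\end{equation}
Let $\Psi_{x,\delta}(z,t)$ be the point with normal coordinates $(rz_1,\delta^{1/2}z',\delta t)$, and put $B(x,\delta)=\Psi_{x,\delta}(\B)$. For a closed set $Z$, let $\varrho(x,Z)$ be the largest $\delta\le\delta_0$ with $B(x,\delta)\cap Z=\emptyset$.

\begin{lemma}\label{scale}
If $x_j\in K$ and $\delta_j\to0$, a subsequence of the structures $\Psi_{x_j,\delta_j}^*\HH$ converges to a model $M_P$ with $\|P\|=1$ and $\deg P\le d$. If $x_j$ is constant, $P$ is homogeneous.
\end{lemma}

\begin{proof}
The rescaled functions $(z,w)$ are CR up to $O(\delta_j^\infty)$. By \eqref{r}, the remainder in \eqref{normal} rescales to $O(r)$ with all derivatives. So we obtain a limit $\Im w=P+|z'|^2+2\Re\langle Q,z'\rangle$ with $\max(\|P\|,\|Q\|)=1$.

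If $n\ge2$, the limit is pseudoconvex, so $P_{z_1\bar z_1}+2\Re\langle Q_{z_1\bar z_1},z'\rangle\ge0$ for all $z'$. Hence $Q=0$ and $P$ is subharmonic. At a fixed $x$, only the terms of lowest degree in $P_x$ survive.
\end{proof}

\begin{lemma}\label{compare}
Let $\Psi_j=\Psi_{x_j,\delta_j}$ and $\wt\Psi_j=\wt\Psi_{y_j,\tilde\delta_j}$ come from two bounded families of normal charts. Suppose $\delta_j\asymp\tilde\delta_j\to0$ and $y_j=\Psi_j(a_j)$ with $a_j$ bounded. Then $r(x_j,\delta_j)\asymp\tilde r(y_j,\tilde\delta_j)$, and a subsequence of $\wt\Psi_j^{-1}\Psi_j$ converges to a CR equivalence between the limit models.
\end{lemma}

\begin{proof}
We drop the index $j$. Let $\tau\ge\tilde\delta$ be minimal with $\tilde r:=\tilde r(y,\tau)\ge r$; then $\tau\to0$. On $\Psi$ of a compact set, Taylor's formula at $y$ expresses $(\tilde z,\tilde w)$ as a holomorphic polynomial in $(z,w)$, up to an error that is negligible after rescaling. This polynomial has bounded degree and coefficients. Its differential at $y$ is uniformly invertible, and $d\tilde w=\pm dw+o(1)$.

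Regard $(Z_1,Z',W)=(\tilde z_1/\tilde r,\tilde z'/\tau^{1/2},\tilde w/\tau)$ as polynomials in the rescaled variables $(z,w)$, vanishing at $a$. Then $Z_1$ is bounded, $\partial_wZ\to0$, and $\partial_wW=(\pm1+o(1))\delta/\tau$. By \eqref{normal},
\[
\Im W=|Z'|^2+O(1+|Z'|)+o(|Z'|^2+|W|).
\]
Suppose $A=\max(\|W\|,\|Z'\|^2)\to\infty$. Then $(Z'/A^{1/2},W/A)$ has a nonzero limit that is independent of $w$ and satisfies $\Im W=|Z'|^2$ on $\C^n$. Applying $\partial\bar\partial$ shows that this limit is constant, hence zero, a contradiction. So $(Z,W)$ converges to a map $(Z(z),cw+g(z))$ with $c=\pm\lim\delta/\tau$, and
\[
Z^*\partial\bar\partial\wt\Phi=c\,\partial\bar\partial\Phi .
\]

If $c=0$, this identity forces $Z$ to be constant. But then $\tau>\tilde\delta$, so $\tilde r=r\gtrsim\tau^{1/2}$, and uniform invertibility bounds $|\partial_{z_1}Z(a)|$ from below. Thus $c\neq0$, that is, $\tau\asymp\delta$. Now $Z$ has generic rank $n$, so $Z_1$ is nonconstant and $\tilde r\asymp r$.

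The transition maps are therefore bounded in $C^\infty$ on compact sets. By symmetry, so are their inverses.
\end{proof}

In particular there is $C_0\ge2$ such that, for small $\delta$,
\begin{equation}\label{engulf}
y\in B(x,\delta)\ \Longrightarrow\ B(y,\delta)\subset B(x,C_0\delta)\ \text{ and }\ B(x,\delta)\subset B(y,C_0\delta).
\end{equation}
We will use two features of these proofs. First, they apply uniformly when $\HH$ varies in a $C^\infty$-compact family of admissible structures. Second, Lemma \ref{compare} remains valid when the two families of charts belong to different structures that agree up to $O(\delta_j^\infty)$, with all derivatives, within distance $O(\delta_j^{1/d})$ of $x_j$.

\section{Maps between models}\label{models}

For a local CR equivalence $F$ from $M_P$ to $M_{\wt P}$, define a function $h$ by $\theta=h\,F^*\wt\theta$. Equivalently, $h=\theta(F^*T)$. If $h$ is constant, then $F^*T=hT$, so locally
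\begin{equation}\label{rigid}
F=(\phi(z),\,w/h+g(z))
\end{equation}
with $\phi$ and $g$ holomorphic. We write $\Phi(z,\zeta)$ for the polarization of $\Phi$, with $\zeta$ in place of $\bar z$.

\begin{lemma}\label{nilpotent}
At a Levi nondegenerate point of a model, $\operatorname{ad}T$ is nilpotent on the algebra $\mathfrak g$ of germs of CR vector fields. Hence a CR vector field on $U\times\R$, where $U$ is a ball in $\{P_{z_1\bar z_1}\ne0\}$, is polynomial in $t$.
\end{lemma}

\begin{proof}
Let $v\in\mathfrak g\otimes\C$ satisfy $[T,v]=\kappa v$ with $\kappa\ne0$. Since $vz$ and $vw$ are CR functions, they have the form $e^{\kappa w}f(z)$ and $e^{\kappa w}g(z)$ with $f,g$ holomorphic. Likewise $v\bar z=e^{\kappa\bar w}\tilde f(\bar z)$ and $v\bar w=e^{\kappa\bar w}\tilde g(\bar z)$. The identity $\theta(v)=\bar\theta(v)$ becomes
\[
e^{2i\kappa\Phi(z,\zeta)}\big(g(z)-2if(z)\cdot\Phi_z(z,\zeta)\big)=\tilde g(\zeta)+2i\tilde f(\zeta)\cdot\Phi_\zeta(z,\zeta).
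\]
As $z$ varies, the right side spans a finite-dimensional space of functions of $\zeta$. Exponentials of distinct polynomials without constant term are linearly independent over the polynomials, and $z\mapsto\Phi(z,\cdot)$ takes infinitely many values on any open set. So the left side vanishes identically. Thus $\theta(v)=0$ and $v=0$.
\end{proof}

\begin{lemma}\label{commute}
Let $F$ be a germ of CR equivalence between models at a Levi nondegenerate point. If $X=F^*T$ commutes with $T$, then $h$ is constant.
\end{lemma}

\begin{proof}
We have $X=f(z)\cdot\partial_z+g(z)\partial_w$. Let $\rho(x,\bar y)=w(x)-\overline{w(y)}-2i\Phi(z(x),\overline{z(y)})$, with $X$ acting in $x$ and $\overline X$ in $\bar y$. The function $(X+\overline X)\rho$ is independent of $w(x)$ and vanishes where $\rho$ does, so it is zero. Thus $X$ preserves the finite-dimensional span of the functions $\rho(\cdot,\bar y)$.

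It follows that, for $x\in M_P$, the function $\alpha(s)=-\rho(e^{sX}x,\bar x)$ extends to an entire function of $s$. Exchanging the roles of the two models gives a second entire function $\beta$. Since $F$ preserves Segre varieties, for small $s,\tau\in\C$ we have
\[
\tau=\alpha(s)\iff\rho(e^{sX+\tau T}x,\bar x)=0\iff s=\beta(\tau).
\]
So $\alpha$ is an automorphism of $\C$, hence affine. This gives
\[
0=X^2\rho=-X\overline X\rho=2i\textstyle\sum\Phi_{z_\mu\bar z_\nu}f_\mu\bar f_\nu .
\]
The Levi form is definite, so $f=0$, and $X$ is a constant multiple of $T$.
\end{proof}

\begin{theorem}\label{local}
Let $F\colon\Omega\to M_{\wt P}$ be a CR embedding of a connected open set $\Omega\subset M_P$. Then one of the following holds.
\begin{enumerate}
\item[(a)] The function $h$ is constant.
\item[(b)] After replacing $w$ by $-w$ if necessary when $n=1$, we have $P=|p|^2$ for a holomorphic polynomial $p$. With $\pi(z)=(p(z_1),z')$,
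\[
h=c\,|w-\bar b-2i\langle\pi(z),a\rangle|^2,\qquad c\neq0,\quad\Im b=|a|^2 .
\]
The zero set of this polynomial on $M_P$ is the finite nonempty set $\{\pi(z)=a,\ w=b\}$, and $F(x)\to\infty$ if $x\in\Omega$ tends to one of its points.
\end{enumerate}
\end{theorem}

\begin{proof}
\emph{Case 1: some open subset of $\Omega$ is spherical.} There $\mathfrak g=\mathfrak{su}(n+1,1)$. By Lemma \ref{nilpotent}, $T$ lies in the nilradical of a parabolic subalgebra, and so commutes with the center of that nilradical. Near a generic point this center is spanned by $F_0^*T$, where $F_0$ is a local equivalence with the Heisenberg group $\{\Im w=|z|^2\}$.

By Lemma \ref{commute}, $F_0$ has the form \eqref{rigid}, so the K\"ahler metric $\pm i\partial\bar\partial\Phi$ is flat. Therefore $P_{z_1\bar z_1}=\pm|k(z_1)|^2$ locally, with $k$ holomorphic. Polarization shows that $k$ is a polynomial, so $P=\pm|p|^2$. The same holds for $\wt P$, and we may take both signs positive.

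Now $(z,w)\mapsto(\pi(z),w)$ exhibits each model as a branched cover of the Heisenberg group. The complement of the branch set in $\Omega$ is connected, so $F$ covers a single element of $PU(n+1,1)$. If this element fixes $\infty$ we have (a). If it sends a finite point $(a,b)$ to $\infty$ we have (b).

\emph{Case 2: no open subset of $\Omega$ is spherical.} It suffices to show that $h$ is constant near each Levi nondegenerate, nonumbilic point, since such points are dense. Put $X=F^*T$.

Suppose first that $n\ge2$. The Chern tensor is the trace-free part of the curvature of the metric $i\partial\bar\partial\Phi$ \cite{Webster}, which is the product of a surface with flat $\C^{n-1}$. Let $\HH=\HH_1\oplus\HH_2$ be the corresponding splitting. On a unit vector whose $\HH_1$-component has squared length $s$, the Chern tensor takes the value
\[
\kappa\Big(s^2-\frac{4s}{n+2}+\frac2{(n+1)(n+2)}\Big),\qquad\kappa\ne0 .
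\]
The critical set of this function on the unit sphere has three components: the unit spheres of $\HH_1$ and $\HH_2$, and the set $s=2/(n+2)$. So $F$ respects the unordered pair $\{\HH_1,\HH_2\}$. The line $\C T$ is the intersection of the two bundles $\HH_i+\overline\HH_i+[\HH_i,\overline\HH_i]$. Hence $X$ is proportional to $T$, and $h$ is constant.

Now let $n=1$. Then $\dim\mathfrak g\le3$ by Cartan's theorem \cite{Cartan}. By Lemma \ref{commute} we may assume $[T,X]\ne0$. Both fields are ad-nilpotent, so $\mathfrak g$ is the Heisenberg algebra or $\mathfrak{sl}_2(\R)$. We show that in either case there are spherical open sets nearby, which is a contradiction.

In the Heisenberg case, the center is transverse to $H$ at a generic point. The local quotient by its flow is a Riemannian surface with two independent commuting Killing fields. This surface is flat, so the structure is spherical.

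In the other case choose $E,Y\in\mathfrak g$ with $[T,E]=T$, $[T,Y]=2E$ and $[E,Y]=Y$. Near a generic point we can use a new coordinate $s=s(z)\ne0$, and add a function of $z$ to $w$, so that $T=\partial_w$ and $E=w\partial_w+s\partial_s$. The brackets give
\[
Y=(w^2+as^2)\partial_w+(2ws+bs^2)\partial_s ,
\]
and replacing $w$ by $w+bs/2$ makes $b=0$. The hypersurface is $\Im w=\phi(s)$, with $\phi$ homogeneous of degree one. With $\vartheta=\arg s$, tangency of $Y$ along $t=0$ reads $\partial_\vartheta(\phi^2)=\Im(as^2)$. Hence
\[
\phi^2=c|s|^2-\tfrac12\Re(as^2).
\]
Since $\phi$ differs from $P(z(s))$ by a harmonic function, its polarizations $\phi(\cdot,\sigma)$ span a finite-dimensional space. The quadratic form above is not a square, since $\phi$ is not harmonic. So if $a\neq0$, the functions $\phi(\cdot,\sigma)$ have branch points that move with $\sigma$, which is impossible. Thus $\phi$ is a multiple of $|s|=|\sqrt s|^2$, and the structure is spherical.
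\end{proof}

\begin{lemma}\label{entire}
Every CR embedding $F\colon M_P\to M_{\wt P}$ is surjective and has constant $h$. If $F(0)=0$, $|h|=1$ and $\|P\|=\|\wt P\|=1$, then $F$ is an orthogonal linear map of $\C^n\times\R$.
\end{lemma}

\begin{proof}
Since $h$ has no zeros, it is constant by Theorem \ref{local}. Recentering and rescaling the models reduces the first assertion to the second.

In \eqref{rigid}, $\phi$ is entire and locally biholomorphic, and $\phi(0)=0$. As $\Phi$ and $\wt\Phi$ have no pluriharmonic terms, $g=0$ and $\wt\Phi\circ\phi=\pm\Phi$, with the plus sign if $n\ge2$. So $\phi^*$ maps the span of the functions $\wt\Phi(\cdot,\zeta)$ onto that of the functions $\Phi(\cdot,\zeta)$. Each span is the sum of a space of polynomials in $z_1$ and the space of linear functions of $z'$.

If the first span contains a polynomial of degree at least two, it follows that $\phi_1$ is a polynomial in $z_1$ alone. Otherwise $\wt\Phi=\pm|z|^2$. In both cases $\phi=k(z_1)+Az'$, with $k$ polynomial and $A$ linear. The terms of $\wt\Phi\circ\phi$ involving $z'$ show that $A$ is isometric and that $k=k_1(z_1)e$, where $e$ is a unit normal to the image of $A$. The polynomial $k_1$ has no critical points, so $k_1=cz_1$. Finally $\|P\|=\|\wt P\|$ gives $|c|=1$.
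\end{proof}

\section{A regularity theorem}\label{regularity}

For a real vector field $v$, define $\D v\in\operatorname{Hom}(\overline\HH,(TM\otimes\C)/\overline\HH)$ by $(\D v)(\overline L)=[\overline L,v]\bmod\overline\HH$. The operator $\D$ is natural under CR equivalences, and its kernel consists of the CR vector fields. Regularity of this kernel was studied under different hypotheses in \cite{FL}. We need an estimate with a fixed loss of derivatives, and we prove it by blowing up, in the spirit of \cite{Simon}.

In this section $\HH$ ranges over a $C^\infty$-compact family of admissible structures on an open set $U\subset\R^{2n+1}$. Constants are uniform over the family, and H\"older exponents are not integers.

\begin{lemma}\label{linear}
Let $s>0$ and $U'\Subset U$. If $v$ is bounded and $\D v\in C^{s+1}(U)$ in the sense of distributions, then $v\in C^s(U')$ and
\[
\|v\|_{C^s(U')}\le C\big(\|\D v\|_{C^{s+1}(U)}+\|v\|_{L^\infty(U)}\big).
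\]
\end{lemma}

\begin{proof}
We work on a small closed ball $K$. Choose a frame $L_1,\dots,L_n$ of $\HH$ that diagonalizes the Levi form, with $L_2,\dots,L_n$ orthonormal, and a real field $L_0$ transverse to $H$. Write $v=V^0L_0+2\Re\sum V^\alpha L_\alpha$ and $V=(V^0,V^1,V')$. By integrability, $(\D v)(\overline L_\beta)$ has components
\[
\D_\beta V=\overline L_\beta V-\Gamma_\beta V,
\]
where the $\Gamma_\beta$ are smooth matrices. Put
\[
|V|_{y,\delta}=\frac{|V^0|}\delta+\frac{|V^1|}{r(y,\delta)}+\frac{|V'|}{\delta^{1/2}},\qquad
[V]_\delta=\sup_{y\in K}|V(y)|_{y,\delta}.
\]
The Levi determinant at $y$ is $O(\delta/r^2)$. Hence both $|V(y)|_{y,\delta}$ and $|\Psi_{y,\delta}^*v(0)|$ are comparable to $|V^0|/\delta+|v|/r+\ell/\delta^{1/2}$, where $\ell$ is the Levi length of $v-V^0L_0$. By \eqref{r} and Lemma \ref{compare}, every vector $V$ satisfies
\begin{equation}\label{temperate}
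|V|_{y,\delta}\le C(1+|y-y'|/\delta)^{1/2}\,|V|_{y',\delta}.
\end{equation}
For dyadic $\delta$, let $\Delta_\delta$ be the Littlewood--Paley operator at frequency $1/\delta$, with real kernel.

\emph{Step 1.} We claim that for every $N$, for small $\delta$, and for $V$ supported in a fixed compact subset of the interior of $K$,
\begin{equation}\label{key}
[\Delta_\delta V]_\delta\le C\delta^{1/d}\max_\beta[\D_\beta\Delta_\delta V]_\delta+C\delta^N\|V\|_\infty .
\end{equation}
If not, there is a sequence with $\delta\to0$ and $\|V\|_\infty\le\delta^{-N}$ along which $W=\Delta_\delta V$ satisfies $[W]_\delta=1$ and $\delta^{1/d}[\D_\beta W]_\delta\to0$. At a fixed distance from the support, $W=O(\delta^\infty)$.

Choose $y_j$ with $|W(y_j)|_{y_j,\delta}\ge\frac12$. Let $v_j$ be the pullback by $\Psi_j=\Psi_{y_j,\delta}$ of the real field with components $W$. By Lemma \ref{compare} and \eqref{r}, the $v_j$ are locally bounded, $|v_j(0)|\ge c$, and $\D v_j\to0$ locally uniformly.

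There is a Schwartz function $\psi$, with $\hat\psi=0$ near the origin, such that
\begin{equation}\label{reproduce}
W(y)=\int\psi(\sigma)\,W(y-\delta\sigma)\,d\sigma .
\end{equation}
With \eqref{temperate} this gives $[\delta\nabla W]_\delta\le C$. The matrix that converts frame components to components in the unscaled chart at $y_j$ is bounded in $C^1$. Since $|W|=O(r)$, moving the argument of this matrix by $A\delta$ changes $v_j$ by only $O(Ar)$. It follows that, locally, $\partial_tv_j=O(1)$ and $\nabla v_j=O(1/\delta)$.

Let $(z,w)$ be the rescaled chart functions. The functions $v_jz_\alpha$ and $v_jw$ determine $v_j$, and they are annihilated up to $o(1)$ by a frame of $\Psi_j^*\overline\HH$ of the form $\partial_{\bar z_\alpha}+O(1)\partial_t+O(\delta^\infty)$. So their $\bar z$-derivatives and $t$-derivatives are locally bounded, and they are equicontinuous by the Cauchy--Green formula. Thus $v_j$ converges locally uniformly to a field $v_\infty\ne0$ with $\D v_\infty=0$ on a model.

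If $y=\Psi_j(z,t)$, then $\Psi_j^{-1}(y-\delta\sigma)\to(z,t-\xi\cdot\sigma)$, where $\xi\neq0$ is the limit of the unit conormals at $y_j$. By \eqref{temperate} and dominated convergence, \eqref{reproduce} passes to the limit:
\[
v_\infty(z,t)=\int\psi(\sigma)\,v_\infty(z,t-\xi\cdot\sigma)\,d\sigma,\qquad
|v_\infty(z,t)|\lesssim(1+|t|)^{1/2},
\]
locally uniformly in $z$. So $v_\infty$ is smooth in $t$. It is then smooth in all variables, by ellipticity of $\bar\partial_z$. By Lemma \ref{nilpotent} it is polynomial in $t$ for a dense set of $z$. All moments of $\psi$ vanish, so $v_\infty=0$. This contradiction proves \eqref{key}.

\emph{Step 2.} Let $\chi,\chi'$ be cutoff functions with $\chi'=1$ near the support of $\chi$. Then $\D_\beta\Delta_\delta(\chi V)=\Delta_\delta(\chi\D_\beta V)+R(\chi'V)$, where
\[
R=[\overline L_\beta,\Delta_\delta]\chi+\Delta_\delta\circ(\overline L_\beta\chi)-[\Gamma_\beta,\Delta_\delta]\chi .
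\]
The first two terms are scalar operators with kernels $O(\delta^{-2n-1}(1+|y-y'|/\delta)^{-k})$ for every $k$. The kernel of the third has an extra factor $\delta$, which compensates for the ratios of the weights. Up to an operator of norm $O(\delta^\infty)$ on $L^\infty$, $R$ sees only frequencies comparable to $1/\delta$. So \eqref{key} and \eqref{temperate} give
\[
[\Delta_\delta\chi V]_\delta\le C\delta^{1/d}\max_{\delta/8\le\delta'\le8\delta}[\Delta_{\delta'}\chi'V]_{\delta'}
+C\delta^s\big(\|\D v\|_{C^{s+1}}+\|v\|_\infty\big).
\]
Start from the trivial bound $C\delta^{-1}\|v\|_\infty$ and iterate with finitely many nested cutoffs. This removes the first term on the right. Since $|V|\lesssim|V|_{y,\delta}$, the lemma follows.
\end{proof}

\begin{theorem}\label{nonlinear}
Let $f_j$ be smooth CR embeddings of $U$ into a coordinate domain whose CR structures also range over a $C^\infty$-compact family. Suppose the images lie in a fixed compact set, and $\|f_j\|_{C^4}$ and $\|(df_j)^{-1}\|_\infty$ are bounded. Then $f_j$ is bounded in $C^\infty$ on compact sets.
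\end{theorem}

\begin{proof}
Let $\Pi_a$ denote the paraproduct with $a$. We use the following results of Bony \cite{Bony}, which hold locally and with the corresponding bounds. The operator $\Pi_a$ preserves $C^\rho$ if $a$ is bounded, and $\Pi_a-a$ is smoothing if $a$ is smooth. If $a,b\in C^\sigma$ with $\sigma>0$, then $\Pi_a\Pi_b-\Pi_{ab}$ maps $C^\rho$ to $C^{\rho+\sigma}$. If $g\in C^\sigma$ and $\mathcal F$ is smooth, then $\mathcal F(y,g)-\Pi_{\partial_g\mathcal F(y,g)}g\in C^{2\sigma}$.

Suppose $f=f_j$ is bounded in $C^\rho$, with $\rho>3$ irrational. Let $\alpha$ and $\tilde\alpha$ be columns of 1-forms spanning the annihilators of $\overline\HH$ in the source and target. Then $f$ solves $(f^*\tilde\alpha)(\overline L_\beta)=0$, and $f^*\tilde\alpha=G\alpha$ with $G^{\pm1}\in C^{\rho-1}$. Write the linearization of this equation at $f$ as $A\nabla+B$, with $A,B\in C^{\rho-1}$. For any vector field $v$,
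\begin{equation}\label{conjugate}
(A\nabla+B)(df\cdot v)=(\mathcal L_vf^*\tilde\alpha)(\overline L_\beta)=G\,\alpha\big((\D v)(\overline L_\beta)\big).
\end{equation}

Paralinearization gives $\Pi_A\nabla f+\Pi_Bf\in C^{2\rho-2}$. As in Alinhac's paracomposition \cite{Alinhac}, we change the unknown to $v=\Pi_{(df)^{-1}}f\in C^\rho$, so that $f-\Pi_{df}v\in C^{2\rho-1}$. Then
\[
\Pi_{A\,df}\nabla v+\Pi_{A\nabla df+B\,df}\,v\in C^{2\rho-2}.
\]
By \eqref{conjugate}, the two symbols here are $G$ times the smooth coefficients of $\D$. Applying $\Pi_{G^{-1}}$ yields $\D v\in C^{2\rho-2}$. Lemma \ref{linear} now bounds $v$, and hence $f$, in $C^{2\rho-3}$. The iterates of $\rho\mapsto2\rho-3$ tend to infinity.
\end{proof}

\section{A distortion theorem}\label{distortion}

This section proves Theorem \ref{B}. Let $f$ be a CR embedding of an open subset of $M$ into an admissible manifold. Centers of charts are understood to lie near fixed compact sets, on which constants may depend. Let $u=u_f(x)$ be the norm of the map that $df_x$ induces on $TM/H$, and put
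\[
f_{x,\delta}=\Psi_{f(x),u\delta}^{-1}\circ f\circ\Psi_{x,\delta}.
\]
We say $f$ is \emph{regular} at $(x,\delta)$ if $f_{x,\delta}$ is defined on $\overline\B$ and lies within $1/10$ of an orthogonal map in $C^4(\overline\B)$. In that case $u_f\asymp u$ on $B(x,\delta)$, and
\begin{equation}\label{balls}
B(f(x),cu\delta)\subset f(B(x,\delta))\subset B(f(x),Cu\delta).
\end{equation}

\begin{lemma}\label{chain}
Let $\Psi_j=\Psi_{x_j,\delta_j}$ with $\delta_j\to0$, let $\Omega\subset\C^n\times\R$ be open and connected, and let $a\in\Omega$. Suppose that for each compact $L\subset\Omega$ there is $c>0$ such that, for large $j$, the embedding $f_j$ is regular at $(y,c\delta_j)$ for all $y\in\Psi_j(L)$. Let $\wt\Psi_j$ be the chart with center $f_j\Psi_j(a)$ and scale $\tilde\delta_j=u_{f_j}(\Psi_ja)\,\delta_j$, and suppose $\tilde\delta_j\to0$.

Then a subsequence of $F_j=\wt\Psi_j^{-1}f_j\Psi_j$ converges to a CR embedding $F$ of $\Omega$ into a model, and $u_{f_j}(\Psi_ja)/u_{f_j}\circ\Psi_j\to|h|$, the norm of $F^*T$ modulo $H$. The same holds if $\Omega\subset M$, $\Psi_j$ is the identity, and $\delta_j=1$.
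\end{lemma}

\begin{proof}
Any point of $L$ is joined to $a$ by a chain of boundedly many overlapping balls on which $f_j$ is regular. Along the chain $u_{f_j}$ changes by a bounded factor. Lemma \ref{compare}, applied in the source and the target, bounds $F_j$ in $C^4$ and bounds $(dF_j)^{-1}$. Now apply Theorem \ref{nonlinear}. The limit is a local diffeomorphism and a limit of injective maps, so it is injective.
\end{proof}

The next lemma uses the rescaling principle of Zalcman \cite{Zalcman}.

\begin{lemma}\label{koebe}
There is $\eps>0$ with the following property. If $\delta\le\eps$, and $f$ embeds $B(x,\delta)$ onto a set of diameter at most $\eps$, then $f$ is regular at $(x,s)$ for all $s\le\eps\delta$.
\end{lemma}

\begin{proof}
Let $\sigma(y)$ be the supremum of those $s$ for which $f$ is regular at $(y,s')$ for all $s'\le s$. For a fixed $f$, the function $\sigma$ is bounded below on compact sets. Indeed, $f$ carries normal charts to normal charts, once $z'$ is multiplied by $u^{1/2}$ and $w$ by $u$. So by Lemmas \ref{compare} and \ref{entire}, any sequence $f_{y_j,s_j}$ with $s_j\to0$ has a subsequence converging to an orthogonal map.

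Suppose the lemma fails for $f_j,x_j,\delta_j$ and $\eps_j\to0$. Choose $R_j\to\infty$ with $R_j^{2d}\eps_j\to0$. Start at $y=x_j$. As long as possible, replace $y$ by a point $y'\in\Psi_{y,\sigma(y)}(R_j\B)$ with $\sigma(y')<\sigma(y)/C_0$. By \eqref{r} and \eqref{engulf}, all these sets lie in $B(x_j,C_0R_j^{2d}\eps_j\delta_j)\Subset B(x_j,\delta_j)$. So the process stops at some point $y_j$.

Choose $s_j\in[\sigma(y_j),2\sigma(y_j)]$ such that $f_j$ is not regular at $(y_j,s_j)$. By \eqref{balls} at the scale $\sigma(y_j)/2$, we have $u_{f_j}(y_j)s_j\lesssim\eps_j$. Lemma \ref{chain} applies with $\Omega=\C^n\times\R$, and by Lemma \ref{entire} the maps $(f_j)_{y_j,s_j}$ converge to an orthogonal map. This contradicts the choice of $s_j$.
\end{proof}

Thus the regularity hypothesis of Lemma \ref{chain} holds whenever each $f_j\Psi_j(L)$ has diameter at most $\eps$ for large $j$. If these diameters tend to zero, then also $\tilde\delta_j\to0$, by \eqref{balls}.

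We must now understand what happens where the image stops being small. Fix a compact set $K\subset M$, and take $\eps$ small enough to serve for a compact neighborhood of $K$. For $y\in K$ let $U_y\neq M$ be the open Riemannian ball of radius $\eps/2$, and for $f\in\A(M)$ put
\[
Z(f,y)=f^{-1}(M\setminus U_y).
\]
For $x\notin Z=Z(f,y)$, let $\omega(x)$ be the oscillation of $\log u_f$ on $\Psi_{x,\delta}(\frac12\B)$, where $\delta=\varrho(x,Z)$.

\begin{lemma}\label{witness}
There are $\eta,\eta'>0$ with the following property. Suppose $x$ is within $\eta'$ of $K$ and $f(x)$ is within $\eps/4$ of $y$. If $\delta=\varrho(x,Z)$ and $u_f(x)\delta$ are at most $\eta'$, then $\omega(x)>\eta$.
\end{lemma}

\begin{proof}
There is $C_1$ such that the following holds for small $\eta$. If $h$ is a polynomial of degree at most $2d$, and $\log|h|$ has oscillation at most $\eta$ on $\frac12\B$, then $|\nabla\log|h||\le C_1\eta$ on $2\B$. Fix such an $\eta$ with $C_1\eta<\log2$.

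Let $x\notin Z$ be near $K$, with $\delta=\varrho(x,Z)$ small. Choose $b\in\partial\B$ with $\Psi_{x,\delta}(b)\in Z$, and put
\[
x'=\Psi_{x,\delta}((1-c)b),\qquad\delta'=\varrho(x',Z).
\]
By Lemma \ref{compare} and \eqref{r}, we can fix $c>0$ so small that $\delta'\le\delta/4$ and $\Psi_{x,\delta}^{-1}B(x',\delta')$ has diameter less than $\min(1,1/(2C_1))$. Also $\delta'\gtrsim\delta$, because $B(x,\delta)$ misses $Z$.

We claim that if $\delta$ and $u_f(x)\delta$ are small enough and $\omega(x)\le\eta$, then
\begin{equation}\label{step}
\omega(x')\le\eta,\qquad u_f(x')\le2u_f(x),\qquad
\operatorname{dist}(f(x),f(x'))\le C(u_f(x)\delta)^{1/d}.
\end{equation}
Take a sequence of counterexamples with $\delta\to0$, $u_f(x)\delta\to0$ and $C\to\infty$. Lemmas \ref{chain} and \ref{koebe} apply on the union of $\B$ and the limit of the sets $\Psi_{x,\delta}^{-1}B(x',\delta')$. By Theorem \ref{local}, the function $h$ of the limit map is a polynomial of degree at most $2d$. The gradient bound above then gives $\limsup\omega(x')\le\eta/2$ and $\limsup u_f(x')/u_f(x)<2$. Convergence of the rescaled maps gives the third inequality. This proves the claim.

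Suppose now that $x$ is as in the lemma but $\omega(x)\le\eta$. Iterate $x\mapsto x'$. By \eqref{step}, both $\delta$ and $u_f\delta$ are at least halved at each step. So the points and their images move a total distance $O(\eta'^{1/d})$, and the iteration never stops. The points converge to a point of $Z$, whose image lies in $U_y$ if $\eta'$ is small. This contradicts the definition of $Z$.
\end{proof}

\begin{theorem}\label{pole}
Let $f_j\in\A(M)$, let $x_j,y_j\in K$, and let $\Psi_j=\Psi_{x_j,\delta_j}$ with $\delta_j\to0$. Suppose the closed sets $\Psi_j^{-1}Z(f_j,y_j)$ converge locally to a set $Z_\infty\ne\emptyset$. Let $a\notin Z_\infty$, and in the notation of Lemma \ref{chain} suppose that $\operatorname{dist}(f_j\Psi_j(a),y_j)\to0$ and $\tilde\delta_j\to0$.

Then a subsequence of $F_j$ converges on the complement of $Z_\infty$ to an embedding of type \textup{(b)} in Theorem \ref{local}, and $Z_\infty$ is the zero set of its polynomial $h$.
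\end{theorem}

\begin{proof}
Let $\Omega$ be the component of $a$ in the complement of $Z_\infty$. Lemmas \ref{chain} and \ref{koebe} give a limit $F$ on $\Omega$, and by Theorem \ref{local} its function $h$ is a polynomial.

Suppose $h(b)\ne0$ for some $b\in\partial\Omega$. Take $a'\in\Omega$ near $b$, and put $x_j'=\Psi_j(a')$ and $\delta_j'=\varrho(x_j',Z(f_j,y_j))\asymp\delta_j$. By Lemma \ref{compare}, the sets $\Psi_j^{-1}B(x_j',\delta_j')$ converge to an open subset of $\Omega$, whose diameter tends to zero as $a'\to b$. So if $a'$ is close enough to $b$, then $\omega(x_j')<\eta$ for large $j$. This contradicts Lemma \ref{witness}.

Thus $h$ vanishes on the nonempty set $\partial\Omega$, and $F$ has type (b). The set $\{h\ne0\}$ is connected and dense, so it equals $\Omega$, and its complement is $Z_\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Suppose first that, for some compact $K$, there are $f_j\in\A(M)$ and $x_j\in K$ with
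\[
y_j=f_j(x_j)\in K,\qquad u_{f_j}(x_j)\le1,\qquad\delta_j=\varrho(x_j,Z(f_j,y_j))\to0 .
\]
Theorem \ref{pole} applies to a subsequence, with $a=0$. Choose $R$ with $Z_\infty\subset R\B$. The spheres $F_j(R\,\partial\B)$ lie in a fixed ball $R'\B$. By the Jordan--Brouwer theorem, $f_j\Psi_j(R\,\partial\B)$ bounds a compact region $C_j\subset\wt\Psi_j(R'\B)$.

The limit $F$ is unbounded near $Z_\infty$, so $f_j\Psi_j(R\B)\not\subset C_j$ for large $j$. Hence $f_j$ maps $M\setminus\Psi_j(R\B)$ onto $C_j$. It follows that $M$ is compact. Along a subsequence both $\Psi_j(R\B)$ and $C_j$ shrink to points, so $f_j$ is collapsing.

In the remaining case, Lemma \ref{koebe} gives:
\begin{quote}
$(*)$ For each compact $K$ there is $\delta_K>0$ such that $f\in\A(M)$ is regular at $(x,\delta_K)$ whenever $x,f(x)\in K$ and $u_f(x)\le1$.
\end{quote}

Assume that there are $f_j\in\A(M)$ and $x_j\to x$ with $f_j(x_j)\to y$ and $u_{f_j}(x_j)\to0$. By $(*)$, the set of points at which $f_j\to y$ and $u_{f_j}\to0$ is nonempty, open and closed. So it is all of $M$, and $(*)$ also shows that $f_j\to y$ in $C^1$ on compact sets. Some $f=f_j$ is therefore a contraction of a small ball about $y$. Let $o$ be its fixed point and $u=u_f(o)<1$.

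The same argument shows that $f^k\to o$ uniformly on compact sets. By Lemmas \ref{chain} and \ref{koebe}, a subsequence of $G_k=\Psi_{o,u^k}^{-1}f^k$ converges to an embedding $G\colon M\to M_P$, and $P$ is homogeneous by Lemma \ref{scale}. Given $R$, statement $(*)$ and \eqref{balls} provide an $i$ such that
\[
\Psi_{o,u^k}(R\B)\subset f^{k-i}(B(o,\delta_K))\qquad\text{for all }k\ge i .
\]
So $G_k^{-1}(R\B)$ stays in the relatively compact set $f^{-i}(B(o,\delta_K))$. Hence $G$ is surjective, and $M$ is a homogeneous model.

Finally, assume there is no such sequence. We show that the action is proper. Considering inverses as well, we have $u_f(x)\asymp1$ whenever $x$ and $f(x)$ lie in a given compact set $K$. By $(*)$, the inverse function theorem and Theorem \ref{nonlinear}, the maps $f$ and $f^{-1}$ then take values in a fixed compact set $K_1$, and are bounded in $C^\infty$, on balls of a fixed radius $\rho_K$ about $x$ and $f(x)$.

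Let $x_j$ and $f_j(x_j)$ converge, and let $\Omega$ be the set of points $x$ for which $\{f_j(x)\}$ is relatively compact. This set is nonempty and open. Let $b\in\overline\Omega$, let $K$ be a compact neighborhood of $b$, and choose $x\in\Omega$ in the interior of $K$ within $\rho_K$ of $b$. Any subsequence has a further subsequence along which $f_j(x)$ converges. Along it, the uniform bounds on $f_j^{-1}$ give an index $J$ such that $f_J^{-1}f_k(x)\in K$ for all $k\ge J$. Then $f_k(b)\in f_J(K_1)$. Hence $b\in\Omega$, and $\Omega=M$.

The same applies to the inverses. So a subsequence of $f_j$ converges to an automorphism.
\end{proof}

\section{A compactification theorem}\label{compactification}

It remains to prove Theorem \ref{C}. Put $N_m=M_{|z_1|^{2m}}$, and give $z_1,z',w$ the weights $\frac1{2m},\frac12,1$. The model $N_m$ carries the CR vector fields
\[
T=\partial_w,\qquad E=w\partial_w+\tfrac1{2m}z_1\partial_{z_1}+\tfrac12z'\cdot\partial_{z'},\qquad X_0=2wE-w^2\partial_w .
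\]
They satisfy $[T,E]=T$, $[T,X_0]=2E$, $[E,X_0]=X_0$ and $\theta(X_0)=|w|^2$. The inversion
\[
\iota(z,w)=(z_1w^{-1/m},\,z'/w,\,-1/w)
\]
is a CR automorphism of $N_m\setminus\{0\}$ with $\iota^*\theta=|w|^{-2}\theta$ and $\iota^*E=-E$. The Cayley transform identifies $\Sigma_m$ with two copies of $N_m$ glued by $\iota$.

Let $M$ be compact, and let $f_j\to y$ on $M\setminus\{q\}$ be a collapsing sequence. Fix $x_0\ne q$ and write $u_j=u_{f_j}$. By Lemmas \ref{chain} and \ref{koebe}, a subsequence of $\Psi_{f_j(x_0),u_j(x_0)}^{-1}f_j$ converges to an embedding $G$ of $M\setminus\{q\}$ into a model. Put $X=G^*T$. Its norm modulo $H$ is $\mu=\lim u_j(x_0)/u_j$.

\begin{lemma}\label{parabolic}
The embedding $G$ is surjective. The limit model at $q$ is $N_m$ for some $m$, and $\mu\asymp\delta^2$ on $\partial B(q,\delta)$. The field $X$ extends smoothly to $M$, and its part of lowest weight at $q$ is a nonzero multiple of $X_0$.
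\end{lemma}

\begin{proof}
Write $\Psi_\delta=\Psi_{q,\delta}$ and $a=(0,1)\in\C^n\times\R$. The sets $Z(f_j,y)$ are nonempty and shrink to $q$. Given $\delta_i\to0$, choose $j_i\to\infty$ so fast that Theorem \ref{pole} applies to $f_{j_i}$ and $\Psi_{\delta_i}$ with $Z_\infty=\{0\}$, and that $\mu u_{j_i}/u_{j_i}(x_0)\to1$ uniformly outside $\Psi_{\delta_i}(i^{-1}\B)$.

The limit model at $q$ is homogeneous and as in (b), so it is $N_m$, after changing the sign of $w$ if necessary. The polynomial $h$ vanishes at $0$, so $|h|=|w|^2$. Since the sequence $\delta_i$ was arbitrary,
\begin{equation}\label{mu}
\frac{\mu\circ\Psi_\delta}{\mu(\Psi_\delta a)}\longrightarrow|w|^2\qquad(\delta\to0)
\end{equation}
locally uniformly on $N_m\setminus\{0\}$. Comparing the scales $\delta$ and $\delta/2$, we get $\mu=\delta^{2+o(1)}$ on $\partial B(q,\delta)$.

Let $x\in\partial B(q,\delta)$ with $\delta$ small. By Lemma \ref{koebe}, $f_j$ is regular at $(x,c\delta)$ for large $j$, with $c$ independent of $x$. So $f_j(B(x,c\delta))$ contains $B(f_j(x),c'u_j(x)\delta)$, and this ball must omit $f_j(x_0)$. The ratio of its scale to $u_j(x_0)$ tends to $c'\delta/\mu(x)$, which tends to infinity as $x\to q$. By \eqref{engulf}, $G(x)\to\infty$ as $x\to q$. Thus $G$ is proper and open, hence surjective.

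The field $X$ is the limit of the pullbacks by $f_j$ of fields of length $O(u_j(x_0))$. Regularity at $(x,c\delta)$ therefore gives $|X(x)|\lesssim\mu(x)/\delta$, so $X$ is bounded. Cutting off near $q$ shows that $\D X=0$ on $M$ in the sense of distributions. By Lemma \ref{linear}, $X$ is smooth.

After multiplying $z_1$ by a constant, $r(q,\delta)=\delta^{1/2m}$ for small $\delta$. Let $Y$ be the part of $X$ of lowest weight, and let $\kappa$ be that weight. Then $Y=\lim\delta^{-\kappa}\Psi_\delta^*X$ is a nonzero CR vector field on $N_m$, and $|\theta(Y)|=\lim\delta^{-\kappa-1}\mu\circ\Psi_\delta$. By \eqref{mu}, $\theta(Y)=c|w|^2$. Hence $Y=cX_0$ and $\kappa=1$.
\end{proof}

For $n=1$ the next lemma is close to M. Kol\'a\v r's classification of stability groups \cite{Kolar}. We give a direct proof for all $n$.

\begin{lemma}\label{formal}
In a suitable normal chart at $q$, the CR structure of $M$ agrees with that of $N_m$ to infinite order at $q$.
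\end{lemma}

\begin{proof}
Let $\Phi=|z_1|^{2m}+|z'|^2$. The Taylor series of \eqref{normal} at $q$ defines a formal hypersurface $\Im w=\Phi+\psi+\cdots$, where $\psi(z,\bar z,t)$ is homogeneous of weight $1+\kappa$, $\kappa>0$, and the dots have higher weight. After scaling $X$, its Taylor series is a formal holomorphic field $X_0+\cdots$ tangent to this hypersurface.

Let $\mathcal N$ be the space of complex polynomials in $(z,\bar z,t)$, modulo the span of all $\theta(Y)$ and $\overline{\theta(Y)}$. Here $Y$ runs over polynomial holomorphic fields, and $\theta(Y)=Yw-2i\,\partial\Phi(Y)$ is restricted to $N_m$. The formulas
\[
T\cdot\psi=\partial_t\psi,\qquad E\cdot\psi=E\psi-\psi,\qquad X_0\cdot\psi=X_0\psi-2t\psi
\]
define an action of $\mathfrak{sl}_2$ for which $Y\mapsto\theta(Y)$ is equivariant. So $\mathcal N$ is an $\mathfrak{sl}_2$-module. The terms of weight $2+\kappa$ in the tangency equation say that $X_0\cdot\psi=\Im\theta(Y)$, where $Y$ is the part of $X$ of weight $1+\kappa$. Thus $X_0\cdot[\psi]=0$.

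Suppose $[\psi]\ne0$. Then $[\psi]$ is a highest weight vector with $E$-eigenvalue $\kappa$, and it is killed by a power of $T$. So $2\kappa$ is an integer and $T^{2\kappa}\cdot[\psi]\ne0$. The polynomial $T^{2\kappa}\psi$ has weight $1-\kappa$, and constants vanish in $\mathcal N$. Hence $\kappa=\frac12$. Pluriharmonic terms also vanish in $\mathcal N$, so
\[
0\neq T\cdot[\psi]=\sum_{j=1}^{m-1}c_j[S_j],\qquad S_j=z_1^j\bar z_1^{m-j},
\]
and this class is killed by $X_0^2$. With $\alpha=j/m$, we compute
\begin{gather*}
X_0\cdot S_j=((\alpha-1)w-\alpha\bar w)S_j,\\
X_0^2\cdot S_j=\alpha(\alpha-1)(w-\bar w)^2S_j=4\alpha(1-\alpha)\Phi^2S_j .
\end{gather*}
Under the rotations $(z_1,z')\mapsto(e^{i\vartheta/m}z_1,e^{i\vartheta}z')$, the polynomials $\Phi^2S_j$ have the distinct frequencies $2\alpha-1\in(-1,1)$. They have weight $\frac52$. But if $Y$ is a monomial field and $\theta(Y)$ has weight $\frac52$, then the frequency of $\theta(Y)$ is an odd integer. So the classes $[\Phi^2S_j]$ are linearly independent, and all $c_j$ vanish, a contradiction.

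Therefore $\psi=\Im\theta(Y)$ for some $Y$ of weight $\kappa$. The formal change of coordinates $\exp(-Y)$ removes $\psi$, and does not alter $\Phi$ or the leading part of $X$. We repeat this weight by weight and apply Borel's lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
\emph{Step 1: the complement of $q$.} Let $\phi_s$ be the flow of $X$. The map $G$ conjugates it to translation in $t$, so $\phi_j\to q$ on $M\setminus\{q\}$, and $\phi_j$ is itself a collapsing sequence. Put $y_j=\phi_j(x_0)$ and $\delta_j=u_{\phi_j}(x_0)=\mu(y_j)/\mu(x_0)$. By Lemma \ref{parabolic}, applied to this new sequence, $M\setminus\{q\}$ is equivalent to the limit model of the charts $\Psi_{y_j,\delta_j}$.

The estimate for $\mu$ in that lemma gives $\operatorname{dist}(y_j,q)\lesssim\delta_j^{1/4m}$. So by Lemma \ref{formal}, the structures of $M$ and $N_m$ agree up to $O(\delta_j^\infty)$ within distance $O(\delta_j^{1/d})$ of $y_j$. By the remark after Lemma \ref{compare}, we may compute the limit model in $N_m$. At a point with first coordinate $a$, $N_m$ has the normal form
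\[
\Im w=|(a+z_1)^m-a^m|^2+|z'|^2 .
\]
Every rescaled limit of these hypersurfaces is equivalent to $N_m$ or $N_1$. Renaming the map, we have an equivalence $G\colon M\setminus\{q\}\to N_k$ with $k\in\{1,m\}$. By Lemmas \ref{parabolic} and \ref{entire}, the norm of $G^*T$ modulo $H$ still tends to zero at $q$.

\emph{Step 2: the dilations extend.} The map $J=\iota\circ G$ is a homeomorphism between neighborhoods of $q\in M$ and $0\in N_k$, and a CR equivalence away from these points. Let $x\in\partial B(q,\delta)$ and $J(x)\in\partial B(0,\delta')$, with $\delta$ small. By Lemma \ref{koebe}, $J$ is regular at $(x,c\delta)$ and $J^{-1}$ is regular at $(J(x),c\delta')$. The images of the corresponding balls omit $0$ and $q$, so \eqref{balls} gives $\delta'\asymp u_J(x)\delta$.

The field $E$ is invariant under the dilations $\Psi_{0,\delta'}$, so it is bounded in the chart $\Psi_{J(x),\delta'}$. Hence $G^*E=-J^*E$ is bounded near $q$. By Lemma \ref{linear} it extends to a smooth CR vector field on $M$. Its flow fixes $q$ and contracts a neighborhood of $q$ uniformly to $q$. Lemmas \ref{chain} and \ref{koebe}, applied to this flow with base point $q$, give a CR embedding $I$ of a neighborhood of $q$ into $N_m$, with $I(q)=0$.

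\emph{Step 3: the gluing map.} Apply Theorem \ref{local} to $G\circ I^{-1}$ on a punctured ball about $0$. Its function $h$ tends to zero at $0$, so $h=c|w|^2$. Therefore $F=G\circ I^{-1}\circ\iota^{-1}$, which is defined outside a large ball in $N_m$, has a constant factor $h_0$. Define
\[
L(z,t)=F(z,t+s)-(0,s/h_0),\qquad s\text{ large}.
\]
By \eqref{rigid}, this is independent of $s$ and gives a CR embedding $L\colon N_m\to N_k$, which agrees with $F$ outside the ball by analytic continuation. By Lemma \ref{entire}, $L$ is an equivalence.

Thus $L^{-1}\circ G\colon M\setminus\{q\}\to N_m$ is an equivalence that equals $\iota\circ I$ near $q$. Together with $I$, it defines a CR equivalence of $M$ onto $\Sigma_m$.
\end{proof}

\end{document}
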